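\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sing}{\mathrm{Sing}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Free boundary regularity for segregated configurations]
{Free boundary regularity for segregated configurations \\ involving general stable operators}
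\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Free boundary problem, optimal partition, stable operators, improvement of flatness, optimal regularity}

\begin{abstract}
We study segregated configurations and spectral optimal partitions driven by a symmetric stable operator of any order $2s\in(0,2)$, whose kernel is measurable and comparable to that of the fractional Laplacian. No extension problem and no frequency formula are available in this generality. We prove that the densities are $C^{0,s}$, that the cells fill the domain, and that an alternative holds at every free boundary point: either exactly two cells meet along a $C^{1,\alpha}$ hypersurface, or the densities vanish with an order between $s+\gamma$ and $2s-\gamma$. Points of the first kind are found in every ball centered on the free boundary, at a comparable scale. For kernels close to the isotropic one, the remaining points form a set of dimension at most $n-2+\eps$, and the cells have locally finite perimeter.
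\end{abstract}
\maketitle

\section{Introduction}

When several densities diffuse in a domain and are not allowed to overlap, the domain splits into cells, and one wants to know what the walls between the cells look like. For the Laplacian, the densities are Lipschitz continuous and the walls are smooth outside a set of codimension two. We refer to Conti, Terracini and Verzini \cite{CTV}, Caffarelli and Lin \cite{CL}, and Tavares and Terracini \cite{TT}. The study of the same question for the fractional Laplacian was started by Terracini, Verzini and Zilio \cite{TVZ1,TVZ2}. Here we consider densities that diffuse by an anisotropic jump process. We first fix the notation and recall what is known.

\noindent\textbf{Notation.} Let $n,k\ge2$, $s\in(0,1)$ and $\Lambda\ge1$. We denote by $\cK$ the set of kernels
\[
K(y)=\frac{a(y/|y|)}{|y|^{n+2s}},\qquad a\text{ even and measurable},\quad \Lambda^{-1}\le a\le\Lambda .
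\]
It is invariant under rotations, and compact for the weak-$*$ convergence of $a$. We set
\[
Lu(x)=\mathrm{P.V.}\!\int\big(u(x)-u(x+y)\big)K(y)\,dy,
\]
\[
\E(u,v)=\frac12\iint\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)K(x-y)\,dx\,dy,
\]
and $\E(u)=\E(u,u)$. Equations and inequalities involving $L$ are meant in the sense of distributions. The size of $u$ at the point $x$ and at the scale $r$ is measured by
\[
M(u;x,r)=r^{2s}\int\frac{|u(y)|}{(r+|x-y|)^{n+2s}}\,dy,
\]
and $L^1_s$ is the space with norm $M(\,\cdot\,;0,1)$. For $\bu=(u_1,\dots,u_k)=\sum u_i\be_i$ we write $|\bu|=\sum|u_i|$, $M_i(x,r)=M(u_i;x,r)$ and $M(x,r)=\sum M_i(x,r)$. For $\beta\in\R$, we let $t_\pm^\beta=|t|^\beta$ if $\pm t>0$, and $t_\pm^\beta=0$ otherwise.

Given a bounded open set $\Omega$, the problem of finding $k$ disjoint subsets with the least sum of first Dirichlet eigenvalues of $L$ takes the form
\begin{equation}\label{P}
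\min\Big\{\sum_{i=1}^k\E(u_i):\ 0\le u_i\in H^s(\R^n),\ u_i=0\text{ outside }\Omega,\ \int u_iu_j=\delta_{ij}\Big\}.
\end{equation}
The closest earlier results are due to Tortone and Zilio, and to De Silva and Terracini.

\begin{theorem*}[\cite{TZ,DT}]
Let $L=(-\Delta)^s$ and let $\Omega$ be smooth. The minimizers of \eqref{P} are of class $C^{0,s}$. If $s=1/2$, the free boundary of a minimal segregated configuration is a $C^{1,\alpha}$ hypersurface outside a set of lower dimension.
\end{theorem*}

Both results rest on the extension of Caffarelli and Silvestre \cite{CS} and on Almgren's monotonicity formula. The formula bounds the order of vanishing, makes the blow-ups homogeneous and singles out the flat points. Tortone and Zilio expect their results to hold for a much wider class of nonlocal operators, and point to operators that still have an extension. Our aim is to treat the whole class $\cK$, where these tools are missing, and to describe the free boundary as well as the densities. The following class replaces the class $\G^s$ of \cite{TZ}. We fix a constant $A\ge1$ and let $B_\infty=\R^n$.

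\begin{definition}\label{class}
Let $K\in\cK$ and $R\in(0,\infty]$. The class $\G_K(B_R)$ consists of the functions $\bu\not\equiv0$ with nonnegative components $u_i\in L^1_s\cap H^s_\loc(\R^n)$, such that $u_iu_j=0$ for $i\ne j$ and
\begin{itemize}
\item[(1)] for some $\lambda_i\in[0,R^{-2s}]$, $\mu_i:=\lambda_iu_i-Lu_i$ is a nonnegative measure in $\R^n$;
\item[(2)] whenever $B_{2r}(x)\subset B_R$,
\[
\mu_i\big(B_{r/2}(x)\big)^2\le A\,r^{n-4s}\sum_{j\ne i}M_j(x,r)\int_{B_{2r}(x)}u_j ;
\]
\item[(3)] whenever $B_r(x)\subset B_R$, $\Phi-\mathrm{id}\in C^\infty_c(B_r(x);\R^n)$ and $|D\Phi-I|\le1/2$, the functions $\varphi_i=u_i\circ\Phi-u_i$ satisfy
\[
\sum_i\E(2u_i+\varphi_i,\varphi_i)\ge-A\,(r/R)^{2s}\,r^{n-2s}M(x,r)^2 .
\]
\end{itemize}
\end{definition}

\begin{remark}
Condition (2) says that a density can only be held back by the other ones. Condition (3) says that deformations of the domain lower the energy by a negligible amount at most. If $\bu\in\G_K(B_R)$, $B_\rho(x_0)\subset B_R$ and $c,r>0$, then $c\,\bu(x_0+r\,\cdot)\in\G_K(B_{\rho/r})$. We call a constant \emph{universal} if it depends only on $n,k,s,\Lambda,A$.
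\end{remark}

Our main result concerns the free boundary $\Gamma(\bu)=\{x\in B_R:\bu(x)=0\}$.

\begin{theorem}\label{main}
There are universal constants $\alpha,\gamma,c>0$ with the following property. Let $K\in\cK$ and $\bu\in\G_K(B_1)$. Then $\bu\in C^{0,s}_\loc(B_1)$, the set $\Gamma(\bu)$ has Hausdorff dimension at most $n-c$, and every $x_0\in\Gamma(\bu)$ is of exactly one of the following two kinds.
\begin{itemize}
\item[(a)] \emph{Regular points.} Near $x_0$ only two components $u_i,u_j$ are nonzero, and $\Gamma(\bu)$ is a $C^{1,\alpha}$ hypersurface separating them. If $\nu$ is its normal at $x_0$ pointing into $\{u_i>0\}$, then for some $\kappa>0$
\[
\bu(x_0+x)=\kappa\,(x\cdot\nu)_+^s\,\be_i+\kappa\,(x\cdot\nu)_-^s\,\be_j+o(|x|^s).
\]
\item[(b)] \emph{Singular points.} For all small $r$,
\[
r^{2s-\gamma}\le\sup_{B_r(x_0)}|\bu|\le r^{s+\gamma}.
\]
\end{itemize}
A point of $\Gamma(\bu)$ is regular if one of the sets $\{u_i>0\}$ has an interior tangent ball, or a measure theoretic normal, at that point. Moreover, if $x_0\in\Gamma(\bu)$ and $r\le c(1-|x_0|)$, then $B_r(x_0)$ contains a ball of radius $cr$ which is centered on $\Gamma(\bu)$ and has no singular points.
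\end{theorem}

Thus the set $\Sing(\bu)$ of singular points is closed and nowhere dense in $\Gamma(\bu)$. Since all the estimates are uniform in $\cK$, we can say more when the anisotropy is small in an integral sense.

\begin{theorem}\label{sing}
For every $d\in(n-2,n-1)$ there is $\delta>0$, depending only on $d,n,k,s,\Lambda,A$, such that the following holds. If $\|a-1\|_{L^1(S^{n-1})}\le\delta$ and $\bu\in\G_K(B_1)$, then $\mathcal H^d(\Sing(\bu))=0$, and $\Gamma(\bu)$ has locally finite $\mathcal H^{n-1}$ measure.
\end{theorem}

These results apply to optimal partitions.

\begin{theorem}\label{partition}
Let $K\in\cK$ and let $\Omega$ be a bounded open set of class $C^{1,1}$. Problem \eqref{P} has minimizers, and each minimizer $\bu$ belongs to $C^{0,s}(\R^n)$. The cells $\{u_i>0\}$ are open and cover $\Omega$ up to the set $\Gamma=\Omega\cap\{\bu=0\}$, which has dimension less than $n$. The conclusions of Theorems \ref{main} and \ref{sing} hold locally in $\Omega$. In particular, $\Gamma$ is a $C^{1,\alpha}$ hypersurface outside a relatively closed, nowhere dense subset.
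\end{theorem}

The passage from $(-\Delta)^s$ to general kernels was made for the obstacle problem by Caffarelli, Ros-Oton and Serra \cite{CRSe}, and for the one-phase problem by Ros-Oton and Weidner \cite{RW1,RW2}. In the latter, the free boundary condition prescribes the size of the solution. In our problem it only prescribes the ratio of two densities. They may degenerate together, and other densities may lie between them.

We replace Almgren's formula by three arguments. Condition (2), combined with the nonlocality of $L$, gives a doubling inequality. Counting the records of a random walk gives a product estimate in the spirit of Alt, Caffarelli and Friedman \cite{ACF} (see \cite{TVZ2,TTV} for the fractional Laplacian). This count is the classical duality argument of fluctuation theory, which goes back to Sparre Andersen \cite{SA}, \cite[Chapter XII]{Fe}. Finally, a refinement of the count shows that only half-spaces are compatible with the growth $r^s$.

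The improvement of flatness follows the scheme of De Silva \cite{DS}, in the two-phase form of \cite{DFS}. Flatness is assumed at all larger scales, as in \cite{CRS}. The linearized equation on each side of the interface is the one found in \cite{RW2}, and the two sides are coupled by a transmission condition.

We do not obtain the expected bound $n-2$ for the dimension of the singular set of a general kernel. Outside the range of Theorem \ref{sing}, we do not know whether this set is $\mathcal H^{n-1}$-negligible.

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{s2} contains the product estimate. In Section \ref{s3} we prove optimal regularity, doubling and compactness. Section \ref{s4} identifies the points with a flat blow-up. In Section \ref{s5} we prove a Liouville theorem for the linearized problem, which we use in Section \ref{s6} to obtain Theorems \ref{main} and \ref{sing}. Section \ref{s7} deals with optimal partitions.

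\section{Alt-Caffarelli-Friedman type estimates}\label{s2}

\subsection{Linear theory}
We use the following known facts, in which the constants depend only on $n,s,\Lambda$. For (F1) see \cite{CK,Sz}. For the others see \cite{RS,FR}.
\begin{itemize}
\item[(F1)] The operator $P_t=e^{-tL}$ is the convolution with a probability density $h_t$, with $h_t(x)\asymp t(t^{1/2s}+|x|)^{-n-2s}$ and $|\nabla h_t|\le Ct^{-1/2s}h_t$. In particular $P_{r^{2s}}u(x)\asymp M(u;x,r)$ for $u\ge0$.
\item[(F2)] Let $z\in L^1_s$ and $\beta\in\R$. Assume that $z(x_0)=0$ and that, near $x_0$, $z$ is continuous, $z\ge0$ and $Lz\ge\beta$. Then $\int z(x_0+y)K(y)\,dy\le-\beta$.
\item[(F3)] $\|z\|_{C^{0,s}(B_{1/2})}\le C\big(\|Lz\|_{L^\infty(B_1)}+\|z\|_{L^\infty(B_1)}+\|z\|_{L^1_s}\big)$.
\item[(F4)] For $e\ne0$ we have $L(e\cdot x)_+^s=-c_K(e)(e\cdot x)_-^{-s}$, where $c_K$ is positive, even and continuous. Conversely, let $z$ be continuous, with $z=0$ in $\{x_n\le0\}$, $Lz=0$ in $\{x_n>0\}$ and $|z|\le C(1+|x|)^\beta$ for some $\beta<2s$. Then $z$ is a multiple of $(x_n)_+^s$.
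\end{itemize}
We also use the algebraic identity
\begin{equation}\label{ims}
\E(\eta u)=\E(u,\eta^2u)+\frac12\iint u(x)u(y)\big(\eta(x)-\eta(y)\big)^2K(x-y)\,dx\,dy .
\end{equation}

\begin{lemma}\label{sub}
Let $0\le u\in L^1_s$, $\lambda\in[0,1]$ and $\mu=\lambda u-Lu\ge0$ in $\R^n$. Then $\partial_tP_tu=-P_tLu$, $u\le e^{\lambda t}P_tu$, and
\[
\|u\|_{L^\infty(B_5)}+\int(1+|y|)^{-n-2s}\,d\mu(y)\le CM(u;0,1).
\]
\end{lemma}
\begin{proof}
Testing with a cut-off function gives $\mu(B_1(x))\le CM(u;x,1)$ for every $x$. Integrating against $(1+|x|)^{-n-2s}$ gives the bound on $\mu$. By (F1) we may then apply $P_t$ to the equation, and we find $\partial_t(e^{\lambda t}P_tu)=e^{\lambda t}P_t\mu\ge0$. The bound on $u$ is the case $t=1$.
\end{proof}

\subsection{The product estimate}
Fix $t>0$ and $\theta\in[0,1)$. Let $S_0=0,S_1,S_2,\dots$ be the random walk whose steps have density $h_t$. Given a Borel set $D$, we call a time $j\ge1$ a \emph{$D$-record} if $S_j-S_i\in D$ for all $0\le i<j$. We set
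\[
p(D)=\sum_{j\ge0}\theta^j\,\mathbb P(S_1,\dots,S_j\in D),\qquad
q(D)=\sum_{j\ge0}\theta^j\,\mathbb P(\text{no $D$-record in }[1,j]),
\]
where the terms with $j=0$ are equal to $1$.

\begin{lemma}\label{record}
We have $p(D)q(D)\le(1-\theta)^{-1}$. If $D\cap D'=\emptyset$, then $q(D)\ge p(D')$.
\end{lemma}
\begin{proof}
Fix $N$. For $0\le j\le N$, let $E_j$ be the event that $j$ is zero or a $D$-record, and that the walk $S_{j+\,\cdot}-S_j$ has no $D$-record in $[1,N-j]$. If $j'>j$ is a record of $S$, then $j'-j$ is a record of the shifted walk. Hence the events $E_j$ are disjoint. Reversing the order of the first $j$ steps, we find
\[
\mathbb P(E_j)=\mathbb P(S_1,\dots,S_j\in D)\,\mathbb P(\text{no $D$-record in }[1,N-j]).
\]
We multiply $\sum_j\mathbb P(E_j)\le1$ by $\theta^N$ and sum over $N$. The second claim holds because $S_j\in D$ at every $D$-record $j$.
\end{proof}

\begin{lemma}\label{survive}
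Let $0<r\le\rho$, $t=r^{2s}$ and $1-(r/\rho)^{2s}\le\theta<1$. Let $0\le u\in L^1_s$ satisfy $Lu\le\rho^{-2s}u$ in $\R^n$, and let $D=\{u>0\}\cap B_{2\rho}$. Then, for a.e.\ $x\in B_\rho$,
\begin{equation}\label{surv1}
u(x)\le CM(u;0,\rho)\,(r/\rho)^{2s}\sum_{j\ge0}\theta^j\,\mathbb P(x+S_0,\dots,x+S_j\in D).
\end{equation}
Moreover
\begin{equation}\label{surv2}
M(u;0,r)\le CM(u;0,\rho)\,(r/\rho)^{2s}\,p(D).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\rho=1$ and $M(u;0,1)=1$. By Lemma \ref{sub} and (F1), we have $u\le C$ in $B_3$ and $u\le P_t(u\one_{B_3})+Ct$ in $B_2$. Take $\psi\ge0$, bounded in $C^2$, with $\psi=0$ in $B_1$ and $\psi\ge\|u\|_{L^\infty(B_3)}$ outside $B_2$. Then $P_t\psi\le\psi+Ct$. The function $w=(u\one_{B_3}-\psi)_+$ is bounded and vanishes outside $D$, so
\[
w\le\one_D(P_tw+Ct)\le\one_D(\theta P_tw+C't).
\]
Iterating, we bound $w$ by the right-hand side of \eqref{surv1}, a.e.\ in $\R^n$. As $w=u$ in $B_1$, this proves \eqref{surv1}. Integrating against $h_t$, we get $P_tu(0)\le P_tw(0)+Ct\le Ct\,p(D)$, which is \eqref{surv2}.
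\end{proof}

With $\theta=1-(r/\rho)^{2s}$, the two lemmas give the following.

\begin{proposition}\label{acf}
Let $u,u'\in L^1_s$ be nonnegative, with $uu'=0$, $Lu\le\rho^{-2s}u$ and $Lu'\le\rho^{-2s}u'$ in $\R^n$. Then, for all $x\in\R^n$ and $r\le\rho$,
\[
r^{-2s}M(u;x,r)\,M(u';x,r)\le C\rho^{-2s}M(u;x,\rho)\,M(u';x,\rho).
\]
\end{proposition}

\section{Regularity of the densities}\label{s3}

In this section $\bu\in\G_K(B_R)$, and all constants are universal.

\begin{proposition}\label{holder}
If $B_{4\rho}(x_0)\subset B_R$, then $[\bu]_{C^{0,s}(B_\rho(x_0))}\le C\rho^{-s}M(x_0,\rho)$. If in addition $x_0\in\Gamma(\bu)$, then
\begin{equation}\label{quasi}
r^{-s}M(x_0,r)\le C\rho^{-s}M(x_0,\rho)\qquad\text{for }r\le\rho .
\end{equation}
\end{proposition}
\begin{proof}
Let $x_0=0$, $\rho=1$ and $M(0,1)=1$. For $x\in B_1$ and $r\le1$, Lemma \ref{sub}, condition (2) and Proposition \ref{acf} give
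\[
\mu_i(B_{r/2}(x))\le Cr^{n-2s}\min\Big\{M_i(x,r),\sum_{j\ne i}M_j(x,r)\Big\}\le Cr^{n-s}.
\]
We sum over dyadic annuli around $x$, and use Lemma \ref{sub} outside $B_{1/2}(x)$. This yields $P_t|Lu_i|\le Ct^{-1/2}$ in $B_1$ for $t\le1$, and hence $|\nabla P_tLu_i|\le Ct^{-1/2-1/2s}$. Since $u_i=P_1u_i+\int_0^1P_tLu_i\,dt$, for $x,y\in B_1$ we find
\[
|u_i(x)-u_i(y)|\le C|x-y|+C\int_0^1t^{-1/2}\min\{1,|x-y|t^{-1/2s}\}\,dt\le C|x-y|^s .
\]
If $\bu(0)=0$, then $B_1$ contributes at most $Cr^s$ to $M(0,r)$, and its complement at most $Cr^{2s}$.
\end{proof}

The next estimate has no analogue for the Laplacian, where the order of vanishing can be arbitrarily large.

\begin{proposition}\label{doubling}
If $B_{2r}(x)\subset B_R$, then $M(x,r)\le Cr^{-n}\int_{B_{2r}(x)}|\bu|$. There is $\gamma_0>0$ such that $r^{\gamma_0-2s}M(x,r)$ is nonincreasing in this range of radii.
\end{proposition}
\begin{proof}
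Let $x=0$, $r=1$, $M=M(0,1)$ and $m=\int_{B_2}|\bu|$. Fix a nonzero $\varphi\in C^\infty_c(B_{1/2})$ with $0\le\varphi\le1$. Outside $B_2$ we have $-L\varphi\ge c|y|^{-n-2s}$. By (2),
\[
cM_i(0,1)-Cm\le-\int u_iL\varphi\le\mu_i(B_{1/2})\le\sqrt{AMm}.
\]
Summing over $i$ gives $M\le Cm$. Next, the function $J(r)=r^{-2s}M(x,r)$ satisfies
\[
-rJ'(r)=(n+2s)\int\frac{r\,|\bu(y)|\,dy}{(r+|x-y|)^{n+2s+1}}\ge cr^{-n-2s}\int_{B_{2r}(x)}|\bu|\ge\gamma_0J(r).\qedhere
\]
\end{proof}

\begin{corollary}\label{positive}
The set $\Gamma(\bu)$ has Hausdorff dimension at most $n-c$. If all the components except $u_i$ vanish in an open set $D\subset B_R$, then $Lu_i=\lambda_iu_i$ and $u_i>0$ in $D$.
\end{corollary}
\begin{proof}
Let $B_{4r}(x)\subset B_R$. By Proposition \ref{doubling}, $|\bu|\ge cM(x,r)$ at some point of $B_{r/2}(x)$. By Proposition \ref{holder}, a ball of radius $cr$ around that point misses $\Gamma(\bu)$. So $\Gamma(\bu)$ is locally uniformly porous, which gives the first claim. In the second claim, $\mu_i(D)=0$ by (2), and $u_i\not\equiv0$ by the first claim. Hence $u_i>0$ in $D$ by (F2).
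\end{proof}

\begin{proposition}\label{compact}
Let $\bu^m\in\G_{K_m}(B_{R_m})$, with $R_m\to\infty$ and $M(|\bu^m|;0,1)=1$. Along a subsequence, $K_m$ converges weakly-$*$ to some $K\in\cK$, and $\bu^m$ converges to some $\bv\in\G_K(\R^n)$ locally uniformly, in $L^1_s$ and in $H^s_\loc$.
\end{proposition}
\begin{proof}
By Proposition \ref{doubling}, $\int_{|y|>\rho}|\bu^m||y|^{-n-2s}\,dy\le C\rho^{-\gamma_0}$ for $1\le\rho\le R_m/2$. Together with Proposition \ref{holder}, this gives locally uniform convergence and convergence in $L^1_s$. Therefore $\bv\not\equiv0$ and $\mu_i^m\rightharpoonup-Lv_i$, so (1) and (2) pass to the limit.

Let $\E_m$ be the form associated with $K_m$. By (1) and \eqref{ims}, $\bu^m$ is bounded in $H^s_\loc$. Let $z=u_i^m-v_i$ and $\eta\in C_c^\infty$. Again by \eqref{ims},
\[
\E_m(\eta z)=\int\eta^2z\,(\lambda_i^mu_i^m\,dx-d\mu_i^m)-\E_m(v_i,\eta^2z)+o(1).
\]
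The first term tends to zero by uniform convergence. So does the second, because the functions $|\eta^2z(x)-\eta^2z(y)|\,|x-y|^{-n/2-s}$ are bounded in $L^2$ and tend to zero pointwise, hence weakly. Thus the convergence is strong in $H^s_\loc$, and (3) passes to the limit.
\end{proof}

A \emph{blow-up} of $\bu$ at $x_0\in\Gamma(\bu)$ is a limit of $\bu(x_0+r\,\cdot)/M(x_0,r)$ along a sequence $r\to0$. Blow-ups exist, belong to $\G_K(\R^n)$ and vanish at the origin. By Corollary \ref{positive}, they have at least two nonzero components. By a diagonal argument, a blow-up at the origin of a blow-up at $x_0$ is again a blow-up at $x_0$.

\section{Flat profiles}\label{s4}

A \emph{flat profile} is a function $\kappa(x\cdot\nu)_+^s\be_i+\kappa(x\cdot\nu)_-^s\be_j$, with $\kappa>0$, $|\nu|=1$ and $i\ne j$. We call $x_0\in\Gamma(\bu)$ a \emph{flat point} if some blow-up at $x_0$ is a flat profile. In this section we give two criteria for flatness. We write $H^\pm=\{\pm x_n>0\}$, $\Pi=\{x_n=0\}$ and $U_\pm=(x_n)_\pm^s$. From now on $\eta\in C_c^\infty(B_1)$ is fixed, with $0\le\eta\le1$ and $\eta=1$ in $B_{1/2}$.

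\subsection{Solutions in a half-space}
For $\psi\in C^2(\R^n)$ with bounded first and second derivatives, we set
\[
\cL_\pm\psi(x)=\int(x_n+y_n)_\pm^{s-1}\big(\psi(x+y)-\psi(x)-\nabla\psi(x)\cdot y\big)K(y)\,dy .
\]
Differentiating (F4) with respect to $x$ and $e$, we see that $L((x_n)_\pm^{s-1}\ell)=0$ in $H^\pm$ for every affine function $\ell$. Hence
\begin{equation}\label{conj}
L\big((x_n)_\pm^{s-1}\psi\big)=-\cL_\pm\psi\qquad\text{in }H^\pm .
\end{equation}

\begin{lemma}\label{deform}
We have $|\cL_\pm\psi|\le C(\|\nabla\psi\|_\infty+\|D^2\psi\|_\infty)$. If $b=x_n+\eps\psi$, then in $\{b\ne0\}$
\[
L(b_\pm^s)=-c_K(\nabla b)\,b_\mp^{-s}\mp\eps s\,\big(\cL_\pm\psi+o(1)\big)\qquad\text{as }\eps\to0,
\]
locally uniformly in $x$ and uniformly in $K\in\cK$.
\end{lemma}
\begin{proof}
Let $\ell$ be the affine function tangent to $b$ at $x$, and let $b^\sigma=(1-\sigma)\ell+\sigma b$. By (F4), $L(\ell_\pm^s)(x)$ is the first term on the right-hand side. Moreover
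\begin{multline*}
L(b_\pm^s)(x)-L(\ell_\pm^s)(x)\\
=\mp\eps s\int_0^1\!\!\int b^\sigma(x+y)_\pm^{s-1}\big(\psi(x+y)-\psi(x)-\nabla\psi(x)\cdot y\big)K(y)\,dy\,d\sigma .
\end{multline*}
For small $\eps$ we have $\partial_nb^\sigma\ge1/2$, and so $\int_{B_r}|b^\sigma(x+y)|^{s-1}dy\le Cr^{n-1+s}$. The annulus $\{r\le|y|\le2r\}$ thus contributes at most $C\min\{r^{1-s},r^{-s}\}$ to the inner integral, also when $\eps=0$. These bounds are summable over dyadic $r$. On each annulus, $b^\sigma(x+y)_\pm^{s-1}$ converges to $(x_n+y_n)_\pm^{s-1}$ in $L^1$, uniformly for bounded $x$.
\end{proof}

The next two lemmas are nonlocal versions of Hopf's lemma and of the asymptotic development in \cite[Chapter 11]{CSa}.

\begin{lemma}\label{hopf}
Let $z\in L^1_s$ be continuous in $B_1\cap H^+$, with $Lz\ge-\tau$ there. Assume that $z\ge0$ in $B_2$ and $\int_{B_2^c}z_-|y|^{-n-2s}dy\le\tau$. Then
\[
z\ge\Big(c\int_{B_2\setminus B_1}z-C\tau\Big)U_+\qquad\text{in }B_{1/4}.
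\]
\end{lemma}
\begin{proof}
Let $\chi=\eta(2\,\cdot)$. In $B_1\cap H^+$ the function
\[
L(\chi U_+)(x)=U_+L\chi(x)+\int\big(\chi(x)-\chi(x+y)\big)\big(U_+(x+y)-U_+(x)\big)K(y)\,dy
\]
is bounded. Let $\beta>0$, and suppose that $z-\beta\chi U_+$ has a negative infimum $-m$ in $B_2$. This infimum is attained in $B_{1/2}\cap H^+$. Applying (F2) to $z-\beta\chi U_+ +m$, we get $c\int_{B_2\setminus B_1}z-C\tau\le\tau+C\beta$. Hence $z\ge\beta\chi U_+$ for every $\beta$ that violates this inequality.
\end{proof}

\begin{lemma}\label{expand}
Let $z\in L^1_s$. Assume that, for some ball $B$ centered at the origin, $z$ is continuous in $B\cap H^+$, $Lz$ is bounded below there, and $z\ge-C_0U_+$ in $B$. Let $\kappa_r=\inf_{B_r\cap H^+}z/U_+$ and $\kappa=\lim_{r\to0}\kappa_r$. If $\kappa<\infty$, then $r^{-s}z(r\,\cdot)\to\kappa U_+$ in $L^1_\loc(\R^n\setminus\{0\})$ as $r\to0$.
\end{lemma}
\begin{proof}
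Fix $\rho\ge2$. For small $r$, the function $\zeta=r^{-s}z(r\,\cdot)-\kappa_{\rho r}U_+$ is nonnegative in $B_\rho$, and is bounded below by $-CU_+$ in $r^{-1}B$. It satisfies the assumptions of Lemma \ref{hopf} with $\tau=C(\rho^{-s}+r^s)$, where $C$ depends on $z$. Thus
\[
c\int_{B_2\setminus B_1}\zeta\le\kappa_{r/4}-\kappa_{\rho r}+C(\rho^{-s}+r^s).
\]
We let $r\to0$ and then $\rho\to\infty$. Convergence on the other annuli follows by scaling.
\end{proof}

\subsection{Two criteria for flatness}

\begin{proposition}\label{half}
Let $\bv\in\G_K(\R^n)$ with $\bv(0)=0$, and assume that all the components except $v_i$ vanish in $H^+$. Then, along a sequence $r\to0$,
\[
r^{-s}\bv(r\,\cdot)\to\kappa U_+\be_i+\kappa U_-\be_j
\]
in the sense of Proposition \ref{compact}. Here $j\ne i$ and $\kappa=\lim_{r\to0}\inf_{B_r\cap H^+}v_i/U_+>0$.
\end{proposition}
\begin{proof}
By Corollary \ref{positive}, $v_i>0$ and $Lv_i=0$ in $H^+$. So $\kappa>0$ by Lemma \ref{hopf}. By Proposition \ref{holder}, $\kappa<\infty$ and $M(0,r)\asymp r^s$ for small $r$. Hence the rescaled functions have a limit in $\G_K(\R^n)$. Its $i$-th component is $\kappa U_+$, by Lemma \ref{expand}.

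The function $z=-\sum_{j\ne i}v_j$ satisfies $Lz\ge0$, and $0\ge z\ge-CU_-$ in $B_1$. By Lemma \ref{expand} in $H^-$, the other components of the limit add up to $\kappa'U_-$. Here $\kappa'>0$, because the limit has two nonzero components. Since $H^-$ is connected, the limit is $\kappa U_+\be_i+\kappa'U_-\be_j$.

To show that $\kappa=\kappa'$ we use (3) with $\Phi(x)=x+\eps\psi(x)e_n$. Here $0\le\psi\in C_c^\infty$ is independent of $x_n$ near $\Pi$, and $\int_\Pi\psi=1$. With $b=x_n+\eps\psi$, we have $U_\pm\circ\Phi=b_\pm^s$. The absolute value of the second difference of $b_\pm^s$, integrated against $K$, is locally bounded by $C|b|^{-s}$. So the formula of Lemma \ref{deform} holds in the sense of distributions, and
\begin{align*}
\E(b_+^s+U_+,b_+^s-U_+)&=\int\Big(c_K(\nabla b)\,U_+\,b_-^{-s}-c_K(e_n)\,b_+^s\,(x_n)_-^{-s}\Big)dx+o(\eps)\\
&=-\eps\,c_K(e_n)\int_0^1\frac{t^s}{(1-t)^s}\,dt+o(\eps)
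\end{align*}
for both signs of $\eps$. The same computation for $U_-$ gives the opposite value. Thus (3) reads $(\kappa'^2-\kappa^2)\eps\ge o(\eps)$, and $\kappa=\kappa'$.
\end{proof}

\begin{proposition}\label{rigid}
Let $\bu\in\G_K(B_R)$ and $x_0\in\Gamma(\bu)$. If $\limsup_{r\to0}r^{-s}M(x_0,r)>0$, then $x_0$ is a flat point.
\end{proposition}
\begin{proof}
Let $x_0=0$ and $R\ge4$. In this proof the constants may depend on $\bu$. By \eqref{quasi}, $M(0,\rho)\asymp\rho^s$ for $\rho\le1$. Let $\bv$ be a blow-up along $\rho_l\to0$, and choose $i$ with $v_i\not\equiv0$. Set $u=u_i$ and $u'=\sum_{j\ne i}u_j$, and define $v,v'$ in the same way. As $v'\not\equiv0$, we have $M(u;0,\rho_l)M(u';0,\rho_l)\ge c\rho_l^{2s}$. By Proposition \ref{acf} the same is true at all scales, and so
\begin{equation}\label{both}
M(u;0,\rho)\asymp M(u';0,\rho)\asymp\rho^s\qquad\text{for }\rho\le1 .
\end{equation}
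The open sets $V=\{v>0\}$ and $V'=\{v'>0\}$ are disjoint and nonempty, and their union is dense. We claim that
\begin{equation}\label{semigroup}
(V'+V')\cap V=\emptyset\qquad\text{and}\qquad(V+V)\cap V'=\emptyset .
\end{equation}

Assume this for the moment. Then $\overline V$ and $\overline{V'}$ are closed under addition. If $x\in V$ and $m\ge1$ is an integer, then $x/m\notin\overline{V'}$, so $x/m\in\overline V$. Hence $\overline V$ is a convex cone, and so is $\overline{V'}$. They have disjoint interiors and cover $\R^n$, so they are half-spaces. Proposition \ref{half} then shows that $0$ is a flat point.

The two statements in \eqref{semigroup} have the same proof. Suppose that $\xi,\xi'\in V'$ and $\xi+\xi'\in V$. Let $D=\{u>0\}$ and $D'=\{u'>0\}$. There is $\delta>0$ such that, for $\rho=\rho_l$ and all large $l$,
\[
u'\ge\delta\rho^s\ \text{ in }B_{2\delta\rho}(\rho\xi)\cup B_{2\delta\rho}(\rho\xi'),\qquad u>0\ \text{ in }B_{2\delta\rho}(\rho\xi+\rho\xi').
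\]
Set $E_l=B_{\delta\rho}(\rho\xi)$ and $F_l=B_{\delta\rho}(\rho\xi+\rho\xi')$. Since $\bu(0)=0$, these balls miss $B_{\delta\rho}$. Passing to a subsequence, we may assume that they lie in $B_1$ and that the $F_l$ are pairwise disjoint.

Fix $N$, take $r$ much smaller than $\rho_1,\dots,\rho_N$, and consider the random walk with $t=r^{2s}$ and $\theta=1-t$. For $l\le N$ and $\rho=\rho_l$, we look at the finite paths that do the following, in this order:
\begin{itemize}
\item[(i)] spend zero or more steps in $D'\cap B_{\delta\rho}$;
\item[(ii)] spend one or more steps in $E_l$;
\item[(iii)] spend one or more steps in $F_l$;
\item[(iv)] step back into $E_l$, and stay in $D'$ until the end.
\end{itemize}
Such a path has no $D$-record. Indeed, it lies in $D'$ except during (iii). If $j$ is a time of (iii) and $j'$ is a time of (ii), then $S_j-S_{j'}\in B_{2\delta\rho}(\rho\xi')\subset D'$. Moreover, the path determines $l$ and the lengths of its four parts.

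We estimate the contribution of these paths to $q(D)$ by the Markov property. By \eqref{surv2} and \eqref{both}, part (i) gives a factor $p(D'\cap B_{\delta\rho})\ge c(\rho/r)^s$. By (F1), from any point at distance $O(\rho)$, the next step lands in the concentric half of $E_l$, or of $F_l$, with probability at least $c(r/\rho)^{2s}$. By scaling, the walk then stays in the full ball for $c(\rho/r)^{2s}$ steps with probability at least $1/2$, and $\theta^j\ge c$ for that many steps. So each of (ii) and (iii) gives a factor at least $c$. By \eqref{surv1} at the scale $1$, part (iv) gives a factor at least $c(r/\rho)^{2s}\rho^sr^{-2s}=c\rho^{-s}$.

The product of the four factors is at least $cr^{-s}$, with $c$ independent of $l$, $N$ and $r$. Hence $q(D)\ge cNr^{-s}$. On the other hand, $p(D)\ge cr^{-s}$ by \eqref{surv2} and \eqref{both}, and $p(D)q(D)\le r^{-2s}$ by Lemma \ref{record}. This is impossible for large $N$.
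\end{proof}

\section{The linearized problem}\label{s5}

Near a flat point, the displacement of the level sets is governed by the equations $L((x_n)_\pm^{s-1}\phi)=0$ in $H^\pm$, with matching normal derivatives on $\Pi$. It is convenient not to assume continuity across $\Pi$.

\begin{definition}\label{lin}
A \emph{linearized solution} is a pair $\phi_*\le\phi^*$ of functions on $\R^n$, lower and upper semicontinuous respectively, bounded in absolute value by $C(1+|x|)^{1+s/2}$, and equal to the same function $\phi$ outside $\Pi$, such that
\begin{itemize}
\item[(L1)] $L\big((x_n)_\pm^{s-1}\phi\big)=0$ in $H^\pm$;
\item[(L2)] for $f=\phi_*$ and for $f=-\phi^*$, there are no $z\in\Pi$, $\delta>0$ and affine $\ell$ such that $f(z)=\ell(z)$ and $f(x)\ge\ell(x)+\delta|x_n|-o(|x-z|)$ as $x\to z$.
\end{itemize}
\end{definition}

This notion is invariant under dilations, translations along $\Pi$, multiplication by constants and addition of affine functions. We measure negative tails by
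\[
T(f)=\int_{B_2^c}f_-(y)\,|y_n|^{s-1}|y|^{-n-2s}\,dy .
\]

\begin{remark}\label{zoom}
Suppose that $f$ has the growth above and that the inequality forbidden in (L2) holds. Given $\tau>0$, for small $\rho$ the function $\hat f=(f-\ell)(z+\rho\,\cdot)/(\delta\rho)$ satisfies
\begin{equation}\label{kink}
\hat f\ge|x_n|-\tau\ \text{ in }B_2,\qquad T(\hat f-|x_n|)\le\tau,
\end{equation}
and $\hat f(0)=0$. Indeed $T(-|x|)<\infty$, and the complement of a fixed neighborhood of $z$ contributes $O(\rho^s)$ to the tail.
\end{remark}

We will use the barrier
\begin{equation}\label{barrier}
\psi_0=\tfrac14\big(\sqrt{1+x_n^2}-1\big)+4\vartheta\eta .
\end{equation}
The first term is convex, and strictly convex in $x_n$. So there is a universal $c_0>0$ such that $\cL_\pm\psi_0\ge c_0$ in $B_2$ for all small $\vartheta$. Let $C_1$ be such that $K(y-x)\le C_1|y|^{-n-2s}$ for $|x|\le1$ and $|y|\ge2$. We fix $\vartheta>0$ so small that we also have $C_1\vartheta<c_0$. Note that $\psi_0+\frac12|x_n|\le|x_n|$ outside $B_1$.

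\begin{lemma}\label{cross}
If the function $\phi_*$ of a linearized solution satisfies \eqref{kink} with $\tau=\vartheta$, then $\phi_*\ge\vartheta$ in $B_{1/2}$.
\end{lemma}
\begin{proof}
Let $-m$ be the infimum of $\phi_*-\psi_0-\frac12|x_n|$ in $B_2$. It suffices to show that $m\le3\vartheta$. Otherwise the infimum is attained at some $x_0\in B_1$, and $x_0\notin\Pi$ by (L2). Say $x_0\in H^\pm$, and let $z=(x_n)_\pm^{s-1}(\phi-\psi_0-\frac12|x_n|+m)$. By \eqref{conj}, $Lz=\cL_\pm\psi_0\ge c_0$ near $x_0$. Since $\int z(x_0+y)K(y)\,dy\ge-C_1\vartheta$, this contradicts (F2).
\end{proof}

\begin{lemma}\label{linholder}
Every linearized solution is continuous, that is, $\phi_*=\phi^*=\phi$. There are universal $\sigma\in(0,s)$ and $C$ such that, for all $R>0$,
\[
R^\sigma[\phi]_{C^{0,\sigma}(B_R)}\le C\sup_{\rho\ge R}\,(R/\rho)^{1+s/2}\sup_{B_\rho}\big(|\phi_*|+|\phi^*|\big).
\]
\end{lemma}
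\begin{proof}
We first show that there are universal $\beta,\varrho\in(0,1)$ with the following property. If $\phi_*\ge0$ in $B_2$, $T(\phi)\le\beta$, and $\phi\ge1$ on at least half of $(B_2\setminus B_1)\cap H^+$, then $\phi_*\ge\beta$ in $B_\varrho$.

For small $\beta$, Lemma \ref{hopf} applied to $(x_n)_+^{s-1}\phi$ gives $\phi_*\ge c(x_n+|x_n|)$ in $B_{1/4}$. So $\hat f=\phi_*(\rho\,\cdot)/(c\rho)-x_n$ satisfies $\hat f\ge|x_n|$ in $B_{1/(4\rho)}$ and $T(\hat f-|x_n|)\le C\rho^s$. For a small universal $\rho$, Lemma \ref{cross} gives $\phi_*\ge c\rho\vartheta/2$ in $B_{\rho\vartheta/2}$. The property follows, after decreasing $\beta$.

Now we iterate as in \cite{Si}. Let $R=1$, let the supremum in the statement be $1$, and let $z\in\Pi\cap B_1$ and $r_j=(\varrho/2)^j$. We construct nested intervals $I_j$, of length $C_2r_j^\sigma$, which contain the values of $\phi_*$ and $\phi^*$ in $B_{2r_j}(z)$. We start from $I_0=[-C_2/2,C_2/2]$. Given $I_j=[m,m']$, one of the two functions
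\[
2\big(\phi(z+r_jx)-m\big)/|I_j|,\qquad 2\big(m'-\phi(z+r_jx)\big)/|I_j|
\]
is at least $1$ on half of $(B_2\setminus B_1)\cap H^+$. Outside $B_2$, its negative part is at most
\[
2\big((2|x|/\varrho)^\sigma-1\big)+CC_2^{-1}|x|^{1+s/2}.
\]
So its tail is at most $\beta$ if $\sigma$ is small and $C_2$ is large. The property above then provides $I_{j+1}$, as long as $(\varrho/2)^\sigma\ge1-\beta/2$.

Hence $\phi_*(z)=\phi^*(z)$, and $|\phi(x)-\phi(z)|\le C|x-z|^\sigma$ in $B_2(z)$. For $x\in B_1\cap H^\pm$ with projection $z$ on $\Pi$, we apply (F3) to $(y_n)_\pm^{s-1}(\phi(y)-\phi(z))$ in $B_{|x_n|/2}(x)$. This bounds $[\phi]_{C^{0,\sigma}}$ in $B_{|x_n|/4}(x)$. The two estimates together prove the lemma.
\end{proof}

To take incremental quotients, we need to know that (L2) is preserved by sums. The proof uses one more barrier.

\begin{lemma}\label{lip}
Let $Z$ be continuous in $\overline{H^+}$, with the growth of Definition \ref{lin}. Assume that $Z\ge0$ on $\Pi\cap B_1$, $Z\ge-\tau$ in $B_2\cap H^+$, $T(Z\one_{H^+})\le\tau$, and $L((x_n)_+^{s-1}Z)\ge-\tau$ in $B_1\cap H^+$. Then $Z\ge-C\tau x_n$ in $B_{1/2}\cap H^+$.
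\end{lemma}
\begin{proof}
Fix $z\in\Pi\cap B_{1/2}$, and in $\overline{H^+}$ let $\psi=1-\eta(4(x-z))+N(1-e^{-x_n})$. By concavity of the last term, $\cL_+\psi\le C-cN$ in $B_1\cap H^+$. If $Z+\tau\psi$ had a negative minimum $-m$ in $B_2\cap\overline{H^+}$, it would be attained in $B_{1/4}(z)\cap H^+$. Then (F2), applied to $(x_n)_+^{s-1}(Z+\tau\psi+m)$, would give $-C\tau\le\tau(C-cN)$. This is false for a large universal $N$. So $Z\ge-\tau\psi$, and we evaluate this on the vertical line through $z$.
\end{proof}

\begin{lemma}\label{linear}
The sum of two linearized solutions is a linearized solution.
\end{lemma}
\begin{proof}
We start with an observation. Let $\phi$ be a linearized solution, and assume that $\phi|_\Pi$ is touched from below at $\xi$ by a $C^2$ function $\psi$. We may take $\psi$ bounded in $C^2(\R^n)$ and below $\phi$ on $\Pi\cap B_1(\xi)$. By Lemma \ref{lip} on both sides, $\phi-\psi\ge-C|x_n|$ near $\xi$. Let
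\[
\kappa^\pm=\lim_{r\to0}\ \inf_{B_r(\xi)\cap H^\pm}\frac{\phi-\psi}{|x_n|}\in(-\infty,\infty].
\]
By (L2), $\kappa^++\kappa^-\le0$, so both numbers are finite. Lemma \ref{expand}, applied to $(x_n)_\pm^{s-1}(\phi-\psi)$, gives
\begin{equation}\label{slope}
\frac{\phi(\xi+rx)-\phi(\xi)}r\to g\cdot x+\beta|x_n|\quad\text{in }L^1_\loc(\R^n\setminus\Pi),\qquad g\in\R^n,\ \beta\le0 .
\end{equation}

Now let $\phi,\phi'$ be linearized solutions, and suppose that their sum violates (L2). After a change of sign and Remark \ref{zoom}, we may assume that $\phi+\phi'$ vanishes at $0$ and satisfies \eqref{kink}, with $\tau$ as small as we wish. Let $\psi=2\tau(1-\eta(4\,\cdot))$, and let $(\xi,\xi')$ minimize
\[
\phi(x)+\phi'(y)+\psi(x)+\eps^{-1}|x-y|^2\qquad\text{for }x\in\Pi\cap\overline{B_1},\ y\in\Pi\cap\overline{B_2}.
\]
The minimum is nonpositive. As $\eps\to0$, the vector $h=\xi'-\xi$ tends to zero, and eventually $\xi\in B_{1/4}$.

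Let $f=\phi+\phi'(\cdot+h)+\psi$. On $\Pi\cap B_1$ this function has its minimum at $\xi$, and $f(\xi)\le0$. For small $\eps$, the function $Z=f-f(\xi)-|x_n|$ therefore satisfies the assumptions of Lemma \ref{lip} on both sides, with $C\tau$ in place of $\tau$. If $\tau$ is small, we obtain
\[
f\ge f(\xi)+\tfrac12|x_n|\qquad\text{in }B_{1/2}.
\]
But $\phi|_\Pi$ and $\phi'|_\Pi$ are touched from below by $C^2$ functions at $\xi$ and $\xi'$. So $f$ has an expansion of the form \eqref{slope} at $\xi$, with $\beta\le0$. This is a contradiction.
\end{proof}

From now on we fix $\alpha=\sigma/2$.

\begin{proposition}\label{liouville}
A linearized solution with $|\phi|\le C(1+|x|)^{1+\alpha}$ is affine.
\end{proposition}
\begin{proof}
For $h\in\Pi$ let $\Delta_h\phi=\phi(\cdot+h)-\phi$, which is a linearized solution by Lemma \ref{linear}. By Lemma \ref{linholder}, if $\sup_{B_R}|\phi|=O(R^\beta)$ with $\beta\le1+\alpha$, then $\sup_{B_R}|\Delta_h\phi|=O(R^{\beta-\sigma})$. So all the horizontal differences of some fixed order vanish, and $\phi$ is a polynomial in $x'=(x_1,\dots,x_{n-1})$. By the growth assumption,
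\[
\phi=g(x_n)\cdot x'+f(x_n),\qquad|g(x_n)|\le C(1+|x_n|)^\alpha .
\]
The solutions $\Delta_h\phi=g\cdot h$ are constant by Lemma \ref{linholder}, because $\alpha<\sigma$. Hence $f-f(0)$ is a linearized solution. It is $O(|x_n|)$ near $\Pi$ by Lemma \ref{lip}. By (F4), applied to $(x_n)_\pm^{s-1}(f-f(0))$, it is linear on each side of $\Pi$. The two slopes agree by (L2).
\end{proof}

\section{Regularity of the free boundary}\label{s6}

\subsection{Improvement of flatness}
Let $\mathbf U=U_+\be_1+U_-\be_2$. We say that $\bu\in\G_K(B_4)$ is \emph{$\delta$-flat} if
\[
\|\bu-\mathbf U\|_{L^\infty(B_2)}+\|\bu-\mathbf U\|_{L^1_s}<\delta .
\]
We then set $w=u_1^{1/s}-u_2^{1/s}$, so that $u_1=w_+^s$, $u_2=w_-^s$ and $|w-x_n|\le C\delta$ in $B_2$. A priori, other components may be present inside $\{w=0\}$. The next lemma shows that they do not affect the free boundary condition.

\begin{lemma}\label{fbc}
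There is a universal $\delta_1>0$ such that the following holds if $\bu$ is $\delta_1$-flat. Let $x_0\in B_1$, $\tau\in(0,1)$, and let $b$ be a $C^1$ function with $b(x_0)=w(x_0)=0$ and $|\nabla b(x_0)|\ge1/2$. Then neither $w$ nor $-w$ is bounded below by $b+\tau|b|$ near $x_0$.
\end{lemma}
\begin{proof}
Suppose that $w\ge b+\tau|b|$ near $x_0$, and let $g=\nabla b(x_0)$. Then $x_0\in\partial\{u_1>0\}$, so $x_0\in\Gamma(\bu)$, and $M(x_0,r)\asymp r^s$. Along a sequence, $r^{-s}\bu(x_0+r\,\cdot)$ converges to some $\bv\in\G_K(\R^n)$ with
\[
v_1\ge(1+\tau)^s(g\cdot x)_+^s,\qquad v_2\le(1-\tau)^s(g\cdot x)_-^s .
\]
By Proposition \ref{half}, a further rescaling converges to a flat profile with indices $1,j$ and with $\kappa\ge(1+\tau)^s|g|^s$. The bound on $v_2$ excludes $j=2$. If $j\ge3$, Proposition \ref{acf} gives $r^{-2s}M_1(x_0,r)M_j(x_0,r)\le C\delta_1$ for all $r\le1$. In the limit $\kappa^2\le C\delta_1$, which is false for small $\delta_1$. The case of $-w$ is symmetric.
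\end{proof}

\begin{proposition}\label{flat}
There is a universal $\delta_0>0$ such that the following holds if $\bu$ is $\delta_0$-flat. In $B_{1/2}$, the components $u_3,\dots,u_k$ vanish, and $\Gamma(\bu)$ is a $C^{1,\alpha}$ graph in the direction $e_n$, with universal bounds. All its points are of the kind (a) in Theorem \ref{main}.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction.} Fix $\eps_0>0$ with $3\eps_0\sum_{j\ge0}2^{-j\alpha}\le1/4$. Let $x_0\in B_{3/4}$ with $w(x_0)=0$. We show that there are vectors $g_j$, with $g_0=e_n$, such that
\begin{equation}\label{iter}
|w(x_0+x)-g_j\cdot x|\le\eps_02^{-j(1+\alpha)}\qquad\text{for }|x|\le2^{-j},\quad j\ge0 .
\end{equation}
These inequalities imply $|g_{j+1}-g_j|\le3\eps_02^{-j\alpha}$, and so $|g_j-e_n|\le1/4$. They give
\[
|w(x_0+x)-g(x_0)\cdot x|\le C|x|^{1+\alpha}\quad\text{for }|x|\le1,\qquad|g(x_0)-e_n|\le1/4,
\]
at every zero $x_0\in B_{3/4}$ of $w$. Then $g$ is $C^{0,\alpha}$ on the zero set. Along a vertical line, $w$ passes from negative to positive values at each zero, so it has exactly one zero. Thus $\{w=0\}\cap B_{1/2}$ is a $C^{1,\alpha}$ graph. The open sets $\{u_j>0\}$ with $j\ge3$ are contained in $\{w=0\}$, hence they miss $B_{1/2}$. This proves the proposition, with $\kappa=|g(x_0)|^s$.

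Given $m_0$, \eqref{iter} holds for $j\le m_0$ with $g_j=e_n$, provided that $\delta_0\le\delta_1$ is small. So it suffices to find a universal $m_0$ such that, for $\delta_1$-flat functions and $m\ge m_0$, the validity of \eqref{iter} for $j\le m$ implies its validity for $j=m+1$. Suppose that this fails along a sequence $m\to\infty$, with $\bu$, $K$ and $x_0$ depending on $m$.

\emph{Step 2: the limit.} After a rotation, $g_m=|g_m|e_n$. We may assume that the kernels converge weakly-$*$. We set
\[
r=2^{-m},\quad\eps=\frac{\eps_0r^\alpha}{|g_m|},\quad w_m=\frac{w(x_0+r\,\cdot)}{r|g_m|}=x_n+\eps\phi_m,\quad z_m^\pm=\pm\frac{(w_m)_\pm^s-U_\pm}{s\eps}.
\]
We have $\phi_m(0)=0$, and \eqref{iter} gives $|\phi_m|\le C(1+|x|)^{1+\alpha}$ in $B_{1/r}$. The inequality $|(t+t')_+^s-t_+^s|\le C|t'||t|^{s-1}$ gives $|z_m^\pm|\le C|x_n|^{s-1}|\phi_m|$. Moreover, since $\alpha<s$,
\[
\int_{|x|>1/r}|z_m^\pm|\,|x|^{-n-2s}\,dx\le Cr^s/\eps\to0 .
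\]
By Corollary \ref{positive}, on bounded sets
\begin{equation}\label{eqm}
L(w_m)_\pm^s=O(r^{2s})=o(\eps)\qquad\text{in }\{\pm w_m>0\}.
\end{equation}
By (F3), along a subsequence, $\phi_m$ converges locally uniformly in $\R^n\setminus\Pi$ to a function $\phi$. By dominated convergence, $z_m^\pm\to(x_n)_\pm^{s-1}\phi$ in $L^1_s$. So $\phi$ satisfies (L1) for the limit kernel. As in \cite{BP}, we introduce the half-relaxed limits
\[
\phi_*(x)=\liminf_{m\to\infty,\ y\to x}\phi_m(y),\qquad\phi^*(x)=\limsup_{m\to\infty,\ y\to x}\phi_m(y).
\]

\emph{Step 3: the transmission condition.} Suppose that (L2) fails for $\phi_*$; the case of $-\phi^*$ is symmetric. We perform on $w_m$ the fixed translation and dilation of Remark \ref{zoom}, and we multiply $\eps$ by a constant. We may then assume that $w_m=x_n+\eps(\ell+\phi_m)$ with $\ell$ affine, that $\phi_*(0)=0$, and that $\phi_*$ satisfies \eqref{kink} with $\tau=\vartheta$. With $\psi_0$ as in \eqref{barrier}, let
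\[
b_t=x_n+\eps(\ell+\psi_0-t),\qquad W_t=b_t+\tfrac\eps2|b_t| .
\]
The function $W_t$ is decreasing in $t$. Uniformly for bounded $x$ and $t$,
\[
(w_m-W_t)/\eps=\phi_m-\psi_0-\tfrac12|x_n|+t+o(1).
\]
Let $t_m$ be the least $t$ such that $W_t\le w_m$ in $\overline{B_{3/2}}$. These numbers are bounded. Since $\phi_*(0)=0$, along a subsequence $t_m\to t\ge4\vartheta$. By \eqref{kink}, for large $m$ the contact occurs at a point $x_m\in B_1$. By Lemma \ref{fbc}, $b_{t_m}(x_m)\ne0$. Along a further subsequence its sign $\pm$ is constant.

The function $Z_m=\pm\big((w_m)_\pm^s-(W_{t_m})_\pm^s\big)/(s\eps)$ is nonnegative in $B_{3/2}$ and vanishes at $x_m$. Since $(W_t)_\pm^s=(1\pm\eps/2)^s(b_t)_\pm^s$, Lemma \ref{deform} and \eqref{eqm} give $LZ_m\ge c_0-o(1)$ near $x_m$. By (F2),
\[
\int Z_m(x_m+y)K(y)\,dy\le-c_0+o(1).
\]
On the other hand, $Z_m$ converges in $L^1_s$ to $(x_n)_\pm^{s-1}(\phi-\psi_0-\frac12|x_n|+t)$. This function is nonnegative in $B_2$, and at least $(x_n)_\pm^{s-1}(\phi-|x_n|)$ outside $B_2$. So the integral is at least $-C_1\vartheta-o(1)$, which contradicts $C_1\vartheta<c_0$.

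\emph{Step 4: conclusion.} The pair $(\phi_*,\phi^*)$ of Step 2 is thus a linearized solution. By Lemma \ref{linholder} we have $\phi_*=\phi^*$, which means that $\phi_m\to\phi$ locally uniformly in $\R^n$. By Proposition \ref{liouville}, $\phi=g\cdot x$ for some $g\in\R^n$. Hence $|w_m-(e_n+\eps g)\cdot x|=o(\eps)$ in $B_1$, and \eqref{iter} holds for $j=m+1$ when $m$ is large. This contradiction ends the proof.
\end{proof}

It follows that the flat points are exactly the regular points. Moreover, $\delta_0$-flatness is an open condition. So, in the setting of Proposition \ref{compact},
\begin{equation}\label{usc}
x_m\in\Sing(\bu^m),\quad x_m\to x\qquad\Longrightarrow\qquad x\in\Sing(\bv),
\end{equation}
where for now $\Sing$ denotes the set of free boundary points that are not regular.

\begin{proof}[Proof of Theorem \ref{main}]
The regularity of $\bu$ and the bound on the dimension of $\Gamma(\bu)$ were proved in Section \ref{s3}. The lower bound in (b) holds for every $\gamma<\gamma_0$, by Proposition \ref{doubling}.

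For the upper bound, we claim that there is a universal $\beta\in(0,1/4)$ with the following property. If $\bu\in\G_K(B_R)$, $0\in\Sing(\bu)$ and $r\le\beta R$, then
\[
\rho^{-s}M(0,\rho)\le\tfrac12\,r^{-s}M(0,r)\qquad\text{for some }\rho\in[\beta r,r].
\]
Otherwise, Proposition \ref{compact} and \eqref{usc} produce an entire configuration for which $0$ is not regular and $M(0,\rho)\ge\rho^s/2$ for all $\rho\le1$. This contradicts Proposition \ref{rigid}. Iterating the claim and using \eqref{quasi}, we get $M(0,\beta^jr)\le C2^{-j}\beta^{js}M(0,r)$. By Lemma \ref{sub}, this gives the upper bound in (b) for a small universal $\gamma$.

If $\{u_i>0\}$ has an interior tangent ball or a measure theoretic normal at $x_0$, then the other components of any blow-up vanish in a half-space. So $x_0$ is regular, by Proposition \ref{half}.

Finally, suppose that the last assertion fails along a sequence $c\to0$. Rescaling $B_r(x_0)$ to $B_1$, we get functions $\bu^m$ that converge to an entire configuration $\bv$ with $\bv(0)=0$. Take $y\in B_{1/4}$ with $\bv(y)\ne0$, and let $z\in B_{1/2}$ be a point of $\Gamma(\bv)$ nearest to $y$. There is an interior tangent ball at $z$, so $z$ is a flat point of $\bv$. Then Proposition \ref{flat} applies to $\bu^m$, for all large $m$, in a fixed ball around $z$. This is a contradiction.
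\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{sing}]
We first consider $a\equiv1$ and $\bv\in\G_K(\R^n)$, where the classical argument applies. Let $\mathbf V$ be the extension of $\bv$ to $\R^{n+1}_+$ \cite{CS}. Extensions minimize the weighted Dirichlet energy. So (3) shows that compactly supported deformations of $\overline{\R^{n+1}_+}$ close to the identity do not lower the energy of $\mathbf V$, which yields the Poho\v zaev identity. We also have $\int v_i\,d\mu_i=0$. These are the two identities behind the monotonicity of Almgren's frequency at the points of $\Gamma(\bv)$; see \cite[Section 2]{TZ}, with $\mathbf f=0$. The frequency of a blow-up is constant, and so all blow-ups are homogeneous.

Suppose that $\mathcal H^d(\Sing(\bv))>0$. By Proposition \ref{compact} and \eqref{usc}, Federer's dimension reduction \cite[Appendix A]{Sim} applies. It gives a homogeneous element of $\G_K(\R^n)$ which depends on one variable and is singular at the origin. This contradicts Proposition \ref{half}. Hence $\mathcal H^d(\Sing(\bv))=0$.

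Now we claim that there is $\delta\in(0,1/2)$ with the following property. If $\|a-1\|_{L^1}\le\delta$ and $\bu\in\G_K(B_{1/\delta})$, then $\Sing(\bu)\cap\overline{B_1}$ is covered by finitely many balls $B_{r_l}(x_l)$, with $x_l\in\overline{B_1}$ and $r_l\le1/2$, such that
\[
\sum_lr_l^d\le\frac12,\qquad\mathcal H^{n-1}\Big(\Gamma(\bu)\cap\overline{B_1}\setminus\bigcup_lB_{r_l}(x_l)\Big)\le\frac1\delta .
\]
Otherwise, a sequence of normalized counterexamples $\bu^m$, with $\delta\to0$, converges to some $\bv$ as above. We cover the compact set $\Sing(\bv)\cap\overline{B_1}$ by balls with $\sum r_l^d\le1/2$. We cover the rest of $\Gamma(\bv)\cap\overline{B_1}$ by finitely many balls in which Proposition \ref{flat} applies. For large $m$, the two families cover $\Gamma(\bu^m)\cap\overline{B_1}$, and Proposition \ref{flat} applies to $\bu^m$ in the balls of the second family. This proves the claim.

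We apply the claim again in each $B_{r_l}(x_l)$, and so on. The radii of the $j$-th generation satisfy $\sum r^{n-1}\le\sum r^d\le2^{-j}$. Therefore $\mathcal H^d(\Sing(\bu)\cap\overline{B_1})=0$ and $\mathcal H^{n-1}(\Gamma(\bu)\cap\overline{B_1})\le2/\delta$. The theorem follows by scaling.
\end{proof}

\section{Minimal solutions}\label{s7}

It remains to show that optimal partitions belong to our class.

\begin{proposition}\label{minimal}
Let $\bu$ be a minimizer of \eqref{P}. There are $A=A(n,k,s,\Lambda)$ and $R_0=R_0(\bu)>0$ such that $\bu(x_0+\cdot)\in\G_K(B_R)$ whenever $R\le R_0$ and $B_R(x_0)\subset\Omega$.
\end{proposition}
\begin{proof}
Let $\lambda_i=\E(u_i)$ and $Q_i(v)=\E(v)-\lambda_i\|v\|_2^2$. By minimality,
\begin{equation}\label{min}
\sum_i\frac{Q_i(v_i)}{\|v_i\|_2^2}\ge0
\end{equation}
for all nonzero $0\le v_i\in H^s(\R^n)$ that vanish outside $\Omega$ and satisfy $v_iv_j=0$ for $i\ne j$.

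Let $0\le\varphi\in C^\infty_c(\R^n)$, and replace $u_i$ by $(u_i-t\varphi)_+$. Truncation does not increase $\E$, and $(u_i-t\varphi)_+^2\ge u_i^2-2tu_i\varphi$. Letting $t\to0^+$ we get $\E(u_i,\varphi)\le\lambda_i\int u_i\varphi$. This is (1), provided that $\lambda_iR_0^{2s}\le1$. In particular $u_i\le e^{\lambda_i}P_1u_i$ is bounded. We take $R_0$ so small that also $\|\bu\|_\infty^2R_0^n\le c$, with $c=c(n,k,s,\Lambda)$ small. Then all the competitors used below satisfy $\|v_i\|_2^2\in[1/2,2]$.

Let $\chi$ be bounded and Lipschitz. Replacing $u_i$ by $(1+t\chi^2)u_i$, we get $\E(u_i,\chi^2u_i)=\lambda_i\int\chi^2u_i^2$. So $Q_i(\chi u_i)$ equals the last term in \eqref{ims}. If $0\le\chi\le1$, $|\nabla\chi|\le C/r$, $\chi$ is constant outside $B_{2r}(x)$ and $r\le R_0$, Lemma \ref{sub} yields
\begin{equation}\label{cut}
0\le Q_i(\chi u_i)\le Cr^{-2s}M_i(x,r)\int_{B_{2r}(x)}u_i .
\end{equation}

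To prove (2), we take $\chi=0$ in $B_r(x)$ and $\chi=1$ outside $B_{2r}(x)$. We use $v_j=\chi u_j$ for $j\ne i$, and $v_i=u_i+t\,\eta((\cdot-x)/r)$. With $m=\mu_i(B_{r/2}(x))$, we have
\[
Q_i(v_i)\le-2tm+C_0t^2r^{n-2s}.
\]
We choose $t=mr^{2s-n}/C_0$, which is at most $C\|\bu\|_\infty$ by Lemma \ref{sub}. Then \eqref{min} gives $m^2r^{2s-n}\le C\sum_{j\ne i}Q_j(v_j)$, and (2) follows from \eqref{cut}.

To prove (3), we use $v_i=u_i\circ\Phi=u_i+\varphi_i$. Write $M=M(x,r)$ and $d_i=\E(2u_i+\varphi_i,\varphi_i)$, so that $Q_i(v_i)=d_i-\lambda_i(\|v_i\|_2^2-1)$. By Lemma \ref{sub},
\[
\big|\|v_i\|_2^2-1\big|\le Cr^nM^2\le C(r/R)^n .
\]
Taking $\chi=1$ in $B_{3r/2}(x)$ and $\chi=0$ outside $B_{2r}(x)$ in \eqref{cut}, we get $\E(\chi u_i)\le Cr^{n-2s}M^2$. Since $\varphi_i=(\chi u_i)\circ\Phi-\chi u_i$ is supported in $B_r(x)$, this gives $|d_i|\le Cr^{n-2s}M^2$. Hence \eqref{min} implies
\[
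\sum_id_i\ge-C\big((r/R)^{2s}+(r/R)^n\big)\,r^{n-2s}M^2,
\]
and (3) follows because $n>2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
Minimizers exist by the direct method, since the constraints pass to limits in $L^2$. The interior statements follow from Proposition \ref{minimal} and Theorems \ref{main} and \ref{sing}.

Let $d(x)=\mathrm{dist}(x,\R^n\setminus\Omega)$. The solution of $Lz=1$ in $\Omega$ that vanishes outside $\Omega$ satisfies $z\le Cd^s$ \cite{RS}. Since $Lu_i\le\lambda_i\|u_i\|_\infty$, the comparison principle gives $|\bu|\le Cd^s$. Hence $M(x,\rho)\le C\rho^s$ for $x\in\Omega$ and $\rho=\frac14\min\{d(x),R_0\}$. By Proposition \ref{holder}, $[\bu]_{C^{0,s}(B_\rho(x))}\le C$, uniformly in $x$. Together with $|\bu|\le Cd^s$, this shows that $\bu\in C^{0,s}(\R^n)$.
\end{proof}

\begin{remark}
The exponent $s$ cannot be improved, for any kernel. If $\Omega$ is connected, the free boundary of an optimal partition is not empty. So it contains regular points, and there the densities grow exactly like the power $s$ of the distance.
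\end{remark}

\end{document}
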